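\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thmm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\bE}{{\mathbb E}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\OPN}{\operatorname{Op}_N}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A semicircle law for matrix elements]{A semicircle law for the matrix elements of the quantum cat map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the matrix formed by the matrix elements of a smooth observable between eigenfunctions of the quantum cat map in a spectral window of length $1/L$. For almost all prime values $N$ of the inverse Planck constant, we prove that it obeys Wigner's semicircle law when $L/\log N\to\infty$ and $L\le(\log N)^{3/2-\eps}$, and also when $L$ is a power of $N$ whose exponent tends slowly to zero. The law holds in every window, and for the spectral measure of every single eigenfunction. The Ehrenfest time is the exact threshold: in longer windows the limit is the law of random Toeplitz matrices, and we compute the transition.

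We also show that the trace of this matrix in a random window has a Gaussian limiting distribution when $L\to\infty$ and $L=o(\log N)$.
\end{abstract}
\maketitle

\section{Introduction}
For a quantum system with chaotic classical limit, the matrix of an observable in a basis of eigenfunctions is expected to look random. Feingold and Peres \cite{FP} predicted the variance of its entries, and Eckhardt et al.\ \cite{Eck} predicted that they are Gaussian. One expects moreover that entries belonging to nearby eigenvalues behave independently. In that case the block cut out by a short spectral window should resemble a Wigner matrix, and its eigenvalues should follow the semicircle law.

This last prediction has received much attention in connection with the eigenstate thermalization hypothesis. Numerically, the semicircle appears only once the window is short enough \cite{RDSG}, and the scale at which random matrix behaviour sets in is a subject of current work \cite{Wang,PFK,BFL}. The law has been derived under the assumption that the eigenbasis is Haar distributed \cite{IS}. We know of no earlier proof for a fixed deterministic system. In this paper we give one for the quantum cat map, and we locate the scale.

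\subsection{The quantum cat map}
Let $A\in SL_2(\bZ)$ be hyperbolic, with $A\equiv I\pmod 2$ and eigenvalues $\lambda^{\pm1}$, $|\lambda|>1$. Its quantization \cite{HB,KRHecke} is a unitary operator $U=U_N(A)$ on $L^2(\bZ/N\bZ)$. The inverse Planck constant $N$ will always be prime, and the \emph{Ehrenfest time} is
$$t_E=\frac{\log N}{\log|\lambda|}.$$
By an \emph{observable} we mean a real function $f\in C^\infty(\bT^2)$ of mean zero. Its quantization $\OPN(f)$ is self-adjoint. The classical covariance of two observables is
$$C(f,g)=\sum_{t\in\bZ}\int_{\bT^2}(f\circ A^t)\,g .$$

Let $\psi_j$ be an orthonormal basis of eigenfunctions, $U\psi_j=e(\theta_j)\psi_j$, where $e(x)=e^{2\pi ix}$. Earlier work on fluctuations deals with the diagonal elements $\langle\OPN(f)\psi_j,\psi_j\rangle$. For the Hecke basis, Kurlberg and Rudnick \cite{KRAnnals} conjectured their limiting distribution and computed the second and fourth moments. Rosenzweig \cite{Ros} computed the fifth, and Katz \cite{Katz} proved the Sato--Tate law for the exponential sum that represents a single Fourier mode at split primes.

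Independence between different eigenfunctions was tested in \cite{KRR,Ros} by means of the sums
\begin{equation}\label{eq:P}
P(\theta)=\sum_jh_L(\theta-\theta_j)\langle\OPN(f)\psi_j,\psi_j\rangle,\qquad h_L(\theta)=\sum_{m\in\bZ}h(L(\theta-m)).
\end{equation}
Here $h$ is real, even and supported in $[-\frac12,\frac12]$, with $\int h^2=1$. Kurlberg, Rosenzweig and Rudnick \cite{KRR} found the variance of $P$ when $L/N^{1/2}\to\infty$. Rosenzweig \cite{Ros} showed that the normalized third moment vanishes when $L/N^{2/3}\to\infty$, in support of the conjecture that $\sqrt LP$ is asymptotically Gaussian.

We consider the whole block of matrix elements. A \emph{window} is an arc $I\subset\bR/\bZ$ of length $1/L$. Let $\Pi=\Pi_I$ be the projection onto the span of the $\psi_j$ with $\theta_j\in I$, and set
$$B_f=\sqrt L\;\Pi\OPN(f)\Pi ,$$
an operator on the range of $\Pi$. Write $\mu_I$ for its normalized eigenvalue counting measure. If $\psi$ is a normalized eigenfunction of $U$ with eigenphase in $I$, write $\mu_{I,\psi}$ for the spectral measure of $B_f$ at $\psi$, whose moments are $\langle B_f^k\psi,\psi\rangle$. Then $\mu_I$ is the average of the $\mu_{I,\psi_j}$.

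\subsection{Results}
Densities are taken relative to the set of all primes. In Section \ref{sec:family} we construct a set of primes $\cP$ of density one, and in Section \ref{sec:expsums} a function $\beta(N)\to0$. Both depend only on $A$. Let $\mu_{sc}$ be the measure $\frac1{2\pi}\sqrt{4-u^2}\,du$ on $[-2,2]$.

\begin{thmm}\label{thm:A}
Fix an observable $f$ with $C(f,f)=1$, and fix $\eps>0$. Let $N\to\infty$ in $\cP$, and suppose that either
\begin{enumerate}
\item[(a)] $L/\log N\to\infty$ and $L\le(\log N)^{3/2-\eps}$, or
\item[(b)] $L\ge N^{\beta(N)}$ and $\log L=o(\log N)$.
\end{enumerate}
Then for any windows $I$ of length $1/L$, and any normalized eigenfunctions $\psi$ with eigenphase in $I$, the measures $\mu_{I,\psi}$ and $\mu_I$ converge to $\mu_{sc}$, weakly and in all moments.

If instead $L=N^\alpha$ with $\alpha>0$ fixed and small, then the moments of order at most $c\alpha^{-1/2}$ converge to those of $\mu_{sc}$, where $c>0$ is a constant. The Kolmogorov distance to $\mu_{sc}$ is then $O(\sqrt\alpha)+o(1)$.
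\end{thmm}

There is no averaging over the map, the observable or the position of the window, and $\psi$ need not be a Hecke eigenfunction. We in fact compute all mixed moments of several observables (Theorem \ref{thm:mixed}). In the ranges (a) and (b) the operators $B_f$ converge jointly to a semicircular family with covariance $C(f,g)$, so classically uncorrelated observables become freely independent.

The lower bound on $L$ in (a) is sharp.

\begin{thmm}\label{thm:B}
There are probability measures $\gamma_\tau$, $0\le\tau<\infty$, independent of $A$ and $f$, with the following property. Let $C(f,f)=1$, and let $N\to\infty$ in $\cP$ with $L\to\infty$ and $L/t_E\to\tau$. Then $\mu_I\to\gamma_\tau$, weakly and in all moments, for any windows $I$ of length $1/L$. The measure $\gamma_0$ is the limiting eigenvalue distribution of random symmetric Toeplitz matrices \cite{BDJ,HM}, and
$$\int u^4\,d\gamma_\tau(u)=2+\int_{|y|<1/\tau}\Big(\frac{\sin\pi y}{\pi y}\Big)^4dy .$$
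In particular the $\gamma_\tau$ are distinct, and none of them is $\mu_{sc}$.
\end{thmm}

All the moments of $\gamma_\tau$ are given in \eqref{eq:gamma}. Our last result proves the Gaussian conjecture for $P$ in long windows. Put $\omega(n,m)=n_1m_2-n_2m_1$ and $Q(n)=\omega(n,nA)$, and following \cite{KRAnnals} let
$$f^\sharp(\nu)=\sum_{Q(n)=\nu}(-1)^{n_1n_2}\hat f(n)\in\bR .$$

\begin{thmm}\label{thm:C}
Fix an observable $f$, a window function $h$, and a function $L=L(N)\to\infty$ with $L=o(\log N)$. Let $\theta$ be uniform on $\bR/\bZ$. Then along a set of primes of density one, $\sqrt LP(\theta)$ converges in distribution to a centered Gaussian of variance $\sum_\nu f^\sharp(\nu)^2$.
\end{thmm}

The mechanism behind Theorems \ref{thm:A} and \ref{thm:B} is as follows. Two Fourier modes at times $s$ and $s'$ commute up to a phase. This phase is close to $1$ while $|s-s'|$ is below the Ehrenfest time, and it oscillates afterwards. The oscillation removes the crossing pairings from Wick's formula. For \emph{random} commutation phases this effect was discovered by Speicher \cite{Spe}; see also \cite{MN,ES}. Here the phases are deterministic, and their cancellation comes from estimates for exponential sums.

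We do not reach all window lengths. Section \ref{sec:discussion} describes what remains open.

\section{Background}
\subsection{Quantum mechanics on the torus}
See \cite{KRHecke,KRR} for the facts recalled here. Elements of $\bZ^2$ are row vectors. We have $\OPN(f)=\sum_n\hat f(n)T(n)$, where the $T(n)=T_N(n)$ are unitary, $T(0)$ is the identity, and
\begin{equation}\label{eq:weyl}
T(n)T(m)=e\Big(\frac{\omega(n,m)}{2N}\Big)T(n+m),\qquad U^{-1}T(n)U=T(nA).
\end{equation}
Moreover $|\tr T(n)|=N$ if $n\equiv0\pmod N$, and $\tr T(n)=0$ otherwise.

Since $\lambda$ is irrational, $Q(n)\ne0$ for $n\ne0$. If $N\nmid Q(n)$, then $n$ and $nA$ are independent modulo $N$, so $g\mapsto ng$ is a bijection from the algebra $\bF_N[A]$ onto $\bF_N^2$. For $g\in\bZ[A]$ we have $Q(ng)=\det(g)Q(n)$.

We assume throughout that $N$ is large, so that $A$ is semisimple modulo $N$. Let $\ord(A,N)$ be its order. Then $N$ divides $\det(A^t-I)=2-\tr A^t$ exactly when $\ord(A,N)\mid t$.

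\subsection{Traces}
For a fraction $a/q$ with $N\nmid q$, write $e_N(a/q)=e(a\bar q/N)$, where $q\bar q\equiv1\pmod N$. For $t\ne0$ put
\begin{equation}\label{eq:ct}
c_t=\frac1{\lambda-\lambda^{-1}}\cdot\frac{1+\lambda^t}{1-\lambda^t}=\frac{\lambda^t-\lambda^{-t}}{\lambda-\lambda^{-1}}\cdot\frac1{2-\tr A^t}.
\end{equation}
These are bounded rational numbers with $c_{-t}=-c_t$, and the denominator of $c_t$ divides $2-\tr A^t$. By \cite[\S2]{KRR}, if $\ord(A,N)\nmid t$ then
\begin{equation}\label{eq:trace}
\tr\big(T(n)U^t\big)=\pm\zeta^t(-1)^{n_1n_2}e_N\big(Q(n)c_t/2\big).
\end{equation}
The sign and the number $\zeta$, which has modulus one, do not depend on $t$ or $n$ \cite[\S2.3]{Ros}. In particular $|\tr U^t|=1$ for these $t$. So by the Erd\H os--Tur\'an inequality, every arc $J$ satisfies
\begin{equation}\label{eq:count}
\#\{j:\theta_j\in J\}=N|J|+O\Big(\frac N{\ord(A,N)}+\log N\Big).
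\end{equation}

\subsection{Pairings}\label{sec:pairings}
A \emph{pairing} $\pi$ of $\{1,\dots,k\}$, $k=2m$, is a partition into $m$ blocks of size two. Let $[i]$ be the block containing $i$. Blocks $b=\{i<j\}$ and $c=\{i'<j'\}$ \emph{cross}, written $b\bowtie c$, if $i<i'<j<j'$. An index $i<k$ is a \emph{cut point} if $\{1,\dots,i\}$ is a union of blocks. The cut points divide $\pi$ into \emph{components}, and $\pi$ is \emph{irreducible} if it has no cut point.

Let $S(y)=\sin(\pi y)/(\pi y)$. For an irreducible pairing $\pi$, attach a real variable $y_b$ to each block, with $y_{[1]}=0$. For $|x|\le\frac12$ and $\tau\in[0,\infty]$ put
\begin{align*}
G_{\pi,x}(y)&=e\big(x(y_{[1]}-y_{[k]})\big)\prod_{i=1}^{k-1}S(y_{[i]}-y_{[i+1]}),\\
W_\pi(\tau,x)&=\int_{\bR^{m-1}}G_{\pi,x}(y)\prod_{b\bowtie c}\one\big(|y_b-y_c|<1/\tau\big)\,dy .
\end{align*}
When $m=1$ this means $W_\pi=1$. For a general pairing, define $W_\pi$ as the product over its components. The following lemma is proved in Appendix \ref{app}.

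\begin{lem}\label{lem:W}
Let $\pi$ be a pairing with $m$ blocks.
\begin{enumerate}
\item If $\pi$ is irreducible, then
$$w_\pi(y)=\prod_{i<k}\big(1+|y_{[i]}-y_{[i+1]}|\big)^{-1}$$
has integral at most $(8m)^m$. For every $\pi$, the function $W_\pi$ is continuous in $x$ and $|W_\pi|\le(32m)^m$.
\item If $\pi$ has no crossing, then $W_\pi(\tau,x)=1$. If it has a crossing, then $W_\pi(\infty,x)=0$.
\item The sum of $\int_{-1/2}^{1/2}W_\pi(0,x)\,dx$ over all pairings with $m$ blocks is the $2m$-th moment of the limit law of random symmetric Toeplitz matrices.
\end{enumerate}
\end{lem}

\section{Background on exponential sums}\label{sec:expsums}
\subsection{The results of Bourgain and Chang}
\begin{thm}[{\cite{BouMordell,BC}}]\label{thm:bourgain}
For every $\eps>0$ there is $\delta>0$ with the following property. Let $N$ be a large prime with $\ord(A,N)\ge N^{1/3}$, let $\ell$ be a nonzero linear form on $\bF_N[A]$, and let $\mathcal I$ be an interval of at least $N^\eps$ integers. Then
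$$\Big|\sum_{t\in\mathcal I}e\big(\ell(A^t)/N\big)\Big|\le|\mathcal I|N^{-\delta}.$$
\end{thm}

At a split prime, $\ell(A^t)=a\lambda^t+b\lambda^{-t}$ with $\lambda$ and $\lambda^2$ of large order, and this is the bound of \cite{BouMordell}. At an inert prime, $\ell(A^t)$ is the trace of $a\lambda^t\in\bF_{N^2}$. The order of $\lambda$ then has greatest common divisor at most $2$ with $N-1$, and \cite{BC} applies. A long interval can be cut into short ones, and translating an interval only changes $\ell$.

Letting $\eps$ tend to zero slowly, we fix a function $\beta(N)\to0$, with $\beta(N)\ge(\log N)^{-1/2}$, such that these sums are $o(|\mathcal I|)$ uniformly for $|\mathcal I|\ge N^{\beta(N)/2}$.

The first bound in the next lemma follows from the method of \cite{KRQE,BouCat}. We give the proof because we need uniformity in $v$.

\begin{lem}\label{lem:QUE}
There is $\delta_0>0$ with the following property. Let $N$ be large with $\ord(A,N)\ge N^{1/3}$, let $\psi$ be a normalized eigenfunction of $U$, and let $N\nmid Q(v)$. Then
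$$|\langle T(v)\psi,\psi\rangle|\le N^{-\delta_0},\qquad\|\Pi_JT(v)\psi\|^2\ll|J|$$
for every arc $J$ with $|J|\ge N^{-\delta_0}$.
\end{lem}

\begin{proof}
Put $r=\ord(A,N)$ and $D=r^{-1}\sum_{t=1}^rT(vA^t)$. By \eqref{eq:weyl}, $\langle T(v)\psi,\psi\rangle=\langle D\psi,\psi\rangle$. Expand $\tr(D^*D)^m$. A term can be nonzero only if $\sum_{i=1}^{2m}(-1)^iA^{t_i}\equiv0\pmod N$. Detecting this condition with linear forms on $\bF_N[A]$ gives
$$|\langle T(v)\psi,\psi\rangle|^{2m}\le\tr(D^*D)^m\le\frac1N\sum_\ell\Big|\frac1r\sum_{t=1}^re\Big(\frac{\ell(A^t)}N\Big)\Big|^{2m}\le\frac1N+N^{1-2m\delta},$$
where $\delta$ corresponds to $\eps=1/3$. Take an integer $m\ge1/\delta$ and put $\delta_0=1/(4m)$. This proves the first bound.

The $t$-th Fourier coefficient of the spectral measure of $U$ at $T(v)\psi$ has modulus $|\langle T(v(A^{-t}-I))\psi,\psi\rangle|$. For $0<|t|<r$ this is at most $N^{-\delta_0}$, by the first bound. We may assume $|J|\le1/4$. Integrate a Fej\'er kernel of order $M=\lfloor1/(2|J|)\rfloor<r$, centered on $J$, against this measure. The kernel is $\gg M$ on $J$, so $J$ has measure $\ll M^{-1}+N^{-\delta_0}\ll|J|$.
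\end{proof}

\subsection{Sums over primes}
Write $\bE_X$ for the average over primes $N\in[X,2X)$. Matom\"aki, Radziwi\l\l, Shao, Tao and Ter\"av\"ainen \cite[\S1]{MRSTT} proved by Vinogradov's method that
$$\sum_{\substack{X\le N<2X\\N\text{ prime}}}e(u/N)=\int_X^{2X}e(u/y)\frac{dy}{\log y}+O_{\eps,\kappa}\Big(\frac X{(\log X)^\kappa}\Big)$$
for all $\eps,\kappa>0$ and $|u|\le\exp((\log X)^{3/2-\eps})$. Integration by parts gives, for nonzero $u$ in this range,
\begin{equation}\label{eq:vino}
\bE_X\,e(u/N)\ll_\eps\frac X{|u|}+\frac1{\log X}.
\end{equation}

We also need a standard bound for Kloosterman sums over primes to a small modulus.

\begin{lem}\label{lem:kloos}
Let $a/q$ be a bounded fraction in lowest terms with $1\le q\le X^{1/10}$. Then for every $\kappa>0$,
$$\bE_X\,e_N(a/q)\ll_\kappa\frac1{\varphi(q)}+\frac1{(\log X)^\kappa}.$$
\end{lem}

\begin{proof}
Reciprocity gives
\begin{equation}\label{eq:recip}
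e_N(a/q)=e(-a\bar N/q)\,e\big(a/(qN)\big)=e(-a\bar N/q)+O(1/N),
\end{equation}
where $N\bar N\equiv1\pmod q$. If $q\le(\log X)^{3\kappa+15}$, the Siegel--Walfisz theorem shows that the average is $\mu(q)/\varphi(q)+O((\log X)^{-\kappa})$.

For larger $q$, expand $e(-a\bar N/q)$ in Dirichlet characters. The coefficients are Gauss sums divided by $\varphi(q)$, so they are $\ll q^{-1/3}$. Vaughan's mean value theorem \cite[Ch.~28]{Dav} states that
$$\sum_{d\le q}\ \sideset{}{^*}\sum_{\chi\bmod d}\max_{y\le2X}\Big|\sum_{n\le y}\Lambda(n)\chi(n)\Big|\ll(X+X^{5/6}q+X^{1/2}q^2)(\log X)^4,$$
the inner sum being over primitive characters. The characters modulo $q$ are induced by distinct primitive characters in this sum. Prime powers and primes dividing $q$ contribute $O(qX^{1/2})$ in total. By partial summation the average is $\ll q^{-1/3}(\log X)^5\le(\log X)^{-\kappa}$.
\end{proof}

\section{A family of exponential sums}\label{sec:family}
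We begin with the linear relations among the vectors $nA^s$. Over $\bZ$ they obey the familiar gap principle for lacunary sequences.

\begin{lem}\label{lem:gap}
For each $k$ there is $C_k$ with the following property. Suppose that $\sum_in_iA^{s_i}=0$, with at most $k$ terms and $0<|n_i|\le L$, where $L\ge2$. Sort the $s_i$, and divide the indices into \emph{clusters} by cutting at each gap longer than $C_k\log L$. Then the terms of each cluster sum to zero. In particular no cluster is a singleton.
\end{lem}

\begin{proof}
Choose a nonzero column vector $u$ of algebraic integers of $\bQ(\lambda)$ with $Au=\lambda u$. The map $n\mapsto nu$ is injective on $\bZ^2$. Consider a gap $(s,s')$, and let $v$ be the sum of the terms below it. Then $|vu|\ll L|\lambda|^s$. Since $-v$ is the sum of the terms above the gap, the conjugate of $vu$ is $\ll L|\lambda|^{-s'}$. So the algebraic integer $vu$ has norm $\ll L^2|\lambda|^{s-s'}$. If $C_k$ is large this forces $v=0$.
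\end{proof}

\begin{defn}
A prime $N$ is \emph{$k$-generic} if $\ord(A,N)\ge N^{1/3}$, and if $N\nmid Q(v)$ for every nonzero $v=\sum_in_iA^{s_i}$ having at most $k$ terms and $|n_i|,|s_i|\le N^{1/(5k)}$.
\end{defn}

\begin{lem}\label{lem:generic}
All but $O_k(X^{4/5})$ primes in $[X,2X)$ are $k$-generic.
\end{lem}

\begin{proof}
The nonzero integer $2-\tr A^r$ has $O(r)$ prime factors, so the order condition excludes $O(X^{2/3})$ primes. Put $R=(2X)^{1/(5k)}$. There are $O(R^{3k})$ vectors $v$, and each nonzero $Q(v)$ has $O(R)$ prime factors. Finally $R^{3k+1}\ll X^{4/5}$.
\end{proof}

We now introduce the sums that arise from crossing pairings. Let $E$ be the nonempty edge set of a simple graph on $\{1,\dots,m\}$, with each edge oriented. Fix nonzero $n_1,\dots,n_m\in\bZ^2$. For $\sigma=(\sigma_1,\dots,\sigma_m)\in\bZ^m$ with $\sigma_1=0$, put
\begin{equation}\label{eq:Phi}
\Phi(\sigma)=\sum_{(b,c)\in E}\omega(n_bA^{\sigma_b},n_cA^{\sigma_c}),\qquad\Delta(\sigma)=\max_{(b,c)\in E}|\sigma_b-\sigma_c| .
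\end{equation}

\begin{prop}\label{prop:phases}
There is a set of primes $\cP$ of density one with the following properties. For each $k$, all large $N\in\cP$ are $k$-generic. Moreover, fix $\Phi$ and $\eps>0$, and let $N\to\infty$ in $\cP$ with $L\to\infty$ and $L/t_E\to\tau\in[0,\infty]$. Suppose that
$$L\le(\log N)^{3/2-\eps}\qquad\text{or}\qquad N^{\beta(N)}\le L\le N^{1/(6m)}.$$
Then
\begin{equation}\label{eq:phases}
\frac1{L^{m-1}}\sum_\sigma G\Big(\frac\sigma L\Big)e\Big(\frac{\Phi(\sigma)}N\Big)=\int_{\Delta(y)<1/\tau}G(y)\,dy+o(1),
\end{equation}
uniformly over functions $G$ on $\bR^{m-1}$ that are supported in a fixed cube $[-K,K]^{m-1}$ and have a fixed Lipschitz bound.
\end{prop}

\begin{proof}
\emph{A mean square bound.} Let $X$ be a power of two and put $t_X=\log X/\log|\lambda|$. Let $\Omega$ be the set of $\sigma$ with $\Delta(\sigma)\ge t_X+\sqrt{t_X}$. We claim that if $M\le(\log X)^{3/2-\eps/2}$, then every set $\mathcal B\subset\Omega\cap[-M,M]^{m-1}$ satisfies
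\begin{equation}\label{eq:meansq}
\bE_X\Big|\sum_{\sigma\in\mathcal B}e\big(\Phi(\sigma)/N\big)\Big|^2\ll\frac{M^{2m-2}}{\log X}.
\end{equation}
We may assume $M\gg\log X$, since otherwise $\mathcal B$ is empty.

Each summand of $\Phi$ equals $\omega(n_bA^s,n_c)=z\lambda^s+z'\lambda^{-s}$, where $s=\sigma_b-\sigma_c$ and $z,z'$ are conjugate in $\bQ(\lambda)$. It does not vanish identically in $s$, because $n_b$ and $n_bA$ span $\bQ^2$. Hence $zz'\ne0$, and the summand has size $\asymp|\lambda|^{|s|}$ for large $|s|$.

Expand the square in \eqref{eq:meansq} as a sum over pairs $(\sigma,\sigma')$. The $2|E|$ linear forms $\sigma_b-\sigma_c$ and $\sigma'_b-\sigma'_c$ are distinct, even up to sign. So for all but $O(M^{2m-3})$ pairs, their absolute values differ from one another by more than a large constant. For such a pair one summand dominates, and
$$X|\lambda|^{\sqrt{t_X}}\ll|\Phi(\sigma)-\Phi(\sigma')|\le e^{O(M)}.$$
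Now \eqref{eq:vino} gives \eqref{eq:meansq}.

\emph{The set $\cP$.} Fix an integer $R\ge1$. For each power of two $M\le(\log X)^{3/2-\eps/2}$, divide $[-M,M]^{m-1}$ into cubes of side $M/R$ and intersect each with $\Omega$. This gives $O_R(\log\log X)$ sets $\mathcal B$. By Chebyshev's inequality, a proportion $1-o(1)$ of the primes in $[X,2X)$ satisfy
\begin{equation}\label{eq:cubes}
\Big|\sum_{\sigma\in\mathcal B}e\big(\Phi(\sigma)/N\big)\Big|\le M^{m-1}(\log X)^{-1/4}
\end{equation}
for all these sets at once. Thus each choice of $\Phi$, $R$ and rational $\eps$ defines a set of primes of density one. So does each $k$, by Lemma \ref{lem:generic}. This is a countable family. By a diagonal argument there is a set $\cP$ of density one that is contained in each member up to finitely many elements.

\emph{The first range.} Let $N\in\cP\cap[X,2X)$, so that $t_E=t_X+O(1)$. We split the sum in \eqref{eq:phases} into three parts.

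If $\Delta(\sigma)\le t_X-\sqrt{t_X}$, then $\Phi(\sigma)/N=o(1)$. These terms form a Riemann sum for the integral in \eqref{eq:phases}.

Terms with $|\Delta(\sigma)-t_X|<\sqrt{t_X}$ occur only if $L\gg t_X$. They then contribute $O(\sqrt{t_X}/L)=o(1)$.

For the terms in $\Omega$, choose a power of two $M$ with $KL\le M<2KL$. On each cube of side $M/R$ the function $G(\sigma/L)$ is constant up to $O(1/R)$. By \eqref{eq:cubes} these terms contribute $O(1/R)+o(1)$, and $R$ is arbitrary.

\emph{The second range.} Here $\tau=\infty$, so we must show that the left side of \eqref{eq:phases} is $o(1)$. Choose a vertex $b\ne1$ that lies on an edge, and fix $\sigma_c$ for all $c\ne b$. Up to a constant,
$$\Phi=\omega(n_bA^{\sigma_b},v),\qquad v=\sum_{c\text{ adjacent to }b}\pm n_cA^{\sigma_c}.$$
If $v=0$, then by Lemma \ref{lem:gap} two of the $\sigma_c$ lie within $O(\log L)$ of each other. Such choices contribute $O(\log L/L)$. If $v\ne0$, then $N\nmid Q(v)Q(n_b)$, because $N$ is $m$-generic. Hence $g\mapsto\omega(n_bg,v)$ is a nonzero linear form on $\bF_N[A]$. Cut the range of $\sigma_b$ into intervals of length $\lceil\sqrt L\rceil\ge N^{\beta(N)/2}$. On each of them $G$ is constant up to $O(L^{-1/2})$, and the exponential sum is $o(\sqrt L)$ by the definition of $\beta$.
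\end{proof}

\section{Matrix elements in a window: Proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:window}
Both theorems follow from a computation of mixed moments. Put
$$\alpha_k=\min\Big(\frac{\delta_0}{k+2},\ \frac1{5k(2k+5)}\Big).$$

\begin{thm}\label{thm:mixed}
Fix observables $f_1,\dots,f_k$ and $\eps>0$. Let $N\to\infty$ in $\cP$ with $L\to\infty$ and $L/t_E\to\tau\in[0,\infty]$. Suppose that $L\le(\log N)^{3/2-\eps}$ or $N^{\beta(N)}\le L\le N^{\alpha_k}$. Let $I$ be a window with center $\theta$, and let $\psi$ be a normalized eigenfunction with eigenphase $\theta+x/L\in I$. Then
$$\langle B_{f_1}\cdots B_{f_k}\psi,\psi\rangle=\sum_\pi W_\pi(\tau,x)\prod_{\{i,j\}\in\pi}C(f_i,f_j)+o(1),$$
uniformly in $I$ and $\psi$. The sum runs over pairings of $\{1,\dots,k\}$, and is empty for odd $k$.
\end{thm}

Multiplying $U$ by a scalar, we assume $\theta=0$. Denote the left side by $\mathcal M$. Implied constants may depend on $A$, $k$ and the $f_i$.

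\subsection{Reduction to an exponential sum}
Put $F_i=\sum_{0<|n|\le L}\hat f_i(n)T(n)$. Then $\|F_i\|\ll1$ and $\|F_i-\OPN(f_i)\|\ll L^{-k}$. Since $\Pi\psi=\psi$,
$$\mathcal M=L^{k/2}\langle F_1\Pi F_2\Pi\cdots\Pi F_k\psi,\psi\rangle+o(1).$$

We replace $\Pi$ by a Laurent polynomial in $U$. Put $\eta=L^{-k-2}$ and $T_0=\lceil\eta^{-2}\rceil$. Enlarge $I$ by $\eta$ at both ends, and let $H(\vartheta)=\sum_ta(t)e(t\vartheta)$ be the Fej\'er mean of order $T_0$ of the indicator function of the enlarged arc. Explicitly,
$$a(t)=\Big(1-\frac{|t|}{T_0}\Big)_+\frac{\sin\pi t(L^{-1}+2\eta)}{\pi t}.$$
Therefore
\begin{equation}\label{eq:a}
a(t)\ll\frac1{L+|t|},\qquad\sum_t|a(t)|\ll\log L,
\end{equation}
and $La(t)=S(t/L)+o(1)$ for $t=O(L)$. We have $0\le H\le1$. The tail bound for the Fej\'er kernel gives $|H-\one_I|\ll\eta$ outside two arcs of length $2\eta$, which adjoin $I$ and are disjoint from it. We also write $H$ for the operator $\sum_ta(t)U^t$.

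Put $\phi_j=F_jHF_{j+1}H\cdots HF_k\psi$. Expand, and move the powers of $U$ to the right using \eqref{eq:weyl}. This writes $\phi_j$ as a combination of vectors $T(v)\psi$, with coefficients whose absolute values sum to $O((\log L)^k)$. Each $v$ is a sum of at most $k$ terms $nA^s$ with $|n|\le L$ and $|s|\le kT_0\le N^{1/(5k)}$. Since $N$ is $k$-generic, either $v=0$ or $N\nmid Q(v)$.

If $v=0$, then $\|(\Pi-H)T(v)\psi\|\ll\eta$, because the eigenphase of $\psi$ lies in $I$. If $v\ne0$, this norm is $\ll\eta^{1/2}$ by Lemma \ref{lem:QUE}, because $\eta\ge N^{-\delta_0}$. Thus
$$F_1\Pi\cdots\Pi F_k\psi-\phi_1=\sum_{j=2}^kF_1\Pi\cdots\Pi F_{j-1}(\Pi-H)\phi_j$$
has norm $\ll\eta^{1/2}(\log L)^k=o(L^{-k/2})$. By the same lemma, the terms with $v\ne0$ contribute $O(N^{-\delta_0}(\log L)^k)=o(L^{-k/2})$ to $\langle\phi_1,\psi\rangle$. We conclude that
\begin{equation}\label{eq:M}
\mathcal M=L^{k/2}\sum_{v_1+\dots+v_k=0}\ \prod_{i=1}^k\hat f_i(n_i)\prod_{i=1}^{k-1}a(t_i)e\Big(\frac{xt_i}L\Big)\cdot e\Big(\sum_{i<j}\frac{\omega(v_i,v_j)}{2N}\Big)+o(1).
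\end{equation}
Here the sum runs over $0<|n_i|\le L$ and integers $s_1=0,s_2,\dots,s_k$, and we write $v_i=n_iA^{s_i}$ and $t_i=s_i-s_{i+1}$.

\subsection{Reduction to pairings}
By Lemma \ref{lem:gap}, each term of \eqref{eq:M} determines a partition of $\{1,\dots,k\}$ into $r\le k/2$ clusters. Fix this partition. There are $O((\log L)^k)$ choices for the differences of the $s_i$ within the clusters; fix these too. The edges $(i,i+1)$ make the set of clusters into a connected graph. Choose a spanning tree. The $r-1$ variables $t_i$ on its edges determine all the $s_i$, and by \eqref{eq:a} summing over them costs $O((\log L)^{r-1})$. Each of the other $k-r$ factors $a(t_i)$ is $O(1/L)$. Since the $\hat f_i$ are summable, the terms with $r$ clusters contribute
$$O\big(L^{r-k/2}(\log L)^{2k}\big)$$
in absolute value. This is $o(1)$ unless $r=k/2$, which proves the theorem for odd $k$.

Let $k=2m$. Say that a term \emph{fits} a pairing $\pi$ if $v_i+v_j=0$ for every $\{i,j\}\in\pi$. By Lemma \ref{lem:gap} each block of $\pi$ then lies within a cluster. So a term with $m$ clusters fits exactly one pairing, and every term fits $O(1)$ pairings. We may therefore replace \eqref{eq:M} by a sum over $\pi$ and over the terms that fit $\pi$.

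For a block $b=\{i<j\}$ write $n_b=n_i$, $\sigma_b=s_i$ and $d_b=s_i-s_j$. Then $n_j=-n_bA^{d_b}$ and $d_b\ll\log L$. In $\sum_{i<j}\omega(v_i,v_j)$, the four terms coming from two blocks cancel if the blocks do not cross. If $b\bowtie c$, they add up to $2\omega(n_bA^{\sigma_b},n_cA^{\sigma_c})$. The last factor in \eqref{eq:M} is thus $e(\Phi(\sigma)/N)$, where $\Phi$ is given by \eqref{eq:Phi} for the graph of crossings of $\pi$. We obtain
\begin{equation}\label{eq:M2}
\mathcal M=\sum_\pi\sum_{(n_b,d_b)_b}Z_\pi\prod_{b=\{i<j\}}\hat f_i(n_b)\hat f_j(-n_bA^{d_b})+o(1),
\end{equation}
where $0<|n_b|\le L$, $|n_bA^{d_b}|\le L$, and
$$Z_\pi=L^m\sum_\sigma e\Big(\frac{\Phi(\sigma)}N\Big)\prod_{i=1}^{k-1}a(t_i)e\Big(\frac{xt_i}L\Big).$$

For $n\ne0$ the vectors $nA^d$ are distinct. Hence $\sum_{n,d}\hat f_i(n)\hat f_j(-nA^d)$ converges absolutely, and its value is $C(f_i,f_j)$. By dominated convergence, Theorem \ref{thm:mixed} follows from the next proposition.

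\begin{prop}
We have $Z_\pi\ll1$ uniformly over the terms of \eqref{eq:M2}. For fixed $(n_b,d_b)_b$, we have $Z_\pi=W_\pi(\tau,x)+o(1)$ uniformly in $x$.
\end{prop}

\begin{proof}
Let $i$ be a cut point. Changing $t_i$ translates all the later times together. This does not affect $\Phi$, because crossing blocks lie in the same component and $A$ preserves $\omega$. So the sum over $t_i$ is free, and it equals $H(x/L)=1+O(\eta)$. What remains is the product of the sums $Z$ attached to the components. We may therefore assume that $\pi$ is irreducible.

We have $t_i=\sigma_{[i]}-\sigma_{[i+1]}+O(\log L)$. By \eqref{eq:a}, the term $\sigma$ contributes $O(L^{1-m}w_\pi(\sigma/L))$ to $Z_\pi$. The function $w_\pi$ is integrable by Lemma \ref{lem:W}, and it changes by a bounded factor over any unit cube. Hence $Z_\pi\ll1$, and the contribution of the terms with $\max_b|\sigma_b|>KL$ tends to zero uniformly as $K\to\infty$.

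Now fix $(n_b,d_b)_b$ and $K$. Let $0\le\chi\le1$ be a Lipschitz function of compact support that equals $1$ on $[-K,K]^{m-1}$. After inserting $\chi(\sigma/L)$ into $Z_\pi$, we get
$$\frac1{L^{m-1}}\sum_\sigma(\chi G_{\pi,x})\Big(\frac\sigma L\Big)e\Big(\frac{\Phi(\sigma)}N\Big)+o(1).$$
The functions $\chi G_{\pi,x}$ are Lipschitz uniformly in $x$. If $\pi$ has no crossing, then $\Phi=0$ and this is a Riemann sum. Otherwise Proposition \ref{prop:phases} applies. In both cases we obtain the integral defining $W_\pi(\tau,x)$ with $\chi$ inserted. Let $K\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
Take $f_i=f$ in Theorem \ref{thm:mixed}. In the ranges (a) and (b) it applies for every $k$, with $\tau=\infty$. By Lemma \ref{lem:W}(2), the $k$-th moment of $\mu_{I,\psi}$ tends to the number of noncrossing pairings, which is the $k$-th moment of $\mu_{sc}$. The convergence is uniform in $\psi$, so it also holds for $\mu_I$. Weak convergence follows because $\mu_{sc}$ has compact support.

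If $L=N^\alpha$, the same argument applies whenever $\alpha_k\ge\alpha$, and so for $k\le c\alpha^{-1/2}$. Every weak limit then shares its first $\gg\alpha^{-1/2}$ moments with $\mu_{sc}$. The Christoffel function of order $m$ of $\mu_{sc}$ is $O(1/m)$ on $\bR$. The Chebyshev--Markov--Stieltjes inequalities \cite[\S2.5]{Akh} now bound the Kolmogorov distance by $O(\sqrt\alpha)$. \qed

\subsection{Proof of Theorem \ref{thm:B}}
By \eqref{eq:count} and $\ord(A,N)\ge N^{1/3}$, the numbers $x=L(\theta_j-\theta)$ with $\theta_j\in I$ become equidistributed in $[-\frac12,\frac12]$. Average Theorem \ref{thm:mixed} over the corresponding eigenfunctions. The odd moments of $\mu_I$ tend to zero, and the $2m$-th moment tends to
\begin{equation}\label{eq:gamma}
\sum_\pi\int_{-1/2}^{1/2}W_\pi(\tau,x)\,dx .
\end{equation}
By Lemma \ref{lem:W}(1) this is at most $(2m)^m(32m)^m=(8m)^{2m}$, so Carleman's condition holds. Hence these are the moments of a unique measure $\gamma_\tau$, and $\mu_I\to\gamma_\tau$. Lemma \ref{lem:W}(3) identifies $\gamma_0$.

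For $k=4$ there are two noncrossing pairings. The third pairing has $W_\pi=\int_{|y|<1/\tau}S(y)^3e(-xy)\,dy$, and integrating over $x$ supplies a fourth factor $S(y)$. \qed

\section{Sums of diagonal matrix elements: Proof of Theorem \ref{thm:C}}
The point is that combinations of the numbers $c_t$ have large denominators.

\begin{lem}\label{lem:denom}
Let $t\ge2$, and let $m_1,\dots,m_t$ be integers with $m_t\ne0$. Then the denominator $q$ of $\frac12\sum_{s\le t}m_sc_s$ satisfies $q|m_t|\gg|\lambda|^{\varphi(t)/2}$.
\end{lem}

\begin{proof}
We work with ideals in the ring of integers of $\bQ(\lambda)$. By \eqref{eq:ct}, the number $2q\sum_sm_s/(\lambda^s-1)$ is integral. Let $\mathfrak a$ be the least common multiple of the $\lambda^s-1$ with $s<t$. Then $\lambda^t-1$ divides $2qm_t\mathfrak a$, so $(\lambda^t-1)/\gcd(\lambda^t-1,\mathfrak a)$ divides $2qm_t$.

Let $\Psi_t$ be the $t$-th cyclotomic polynomial. For $s<t$, the ideal $\gcd(\lambda^t-1,\lambda^s-1)=(\lambda^{\gcd(s,t)}-1)$ divides $(\lambda^t-1)/\Psi_t(\lambda)$. The same is then true of $\gcd(\lambda^t-1,\mathfrak a)$, which is the least common multiple of these ideals. Hence $\Psi_t(\lambda)$ divides $2qm_t$. Its norm has absolute value $|\lambda|^{\varphi(t)}\Psi_t(\lambda^{-1})^2$, and
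$$|\Psi_t(\lambda^{-1})|=\prod_{d\mid t}|1-\lambda^{-d}|^{\mu(t/d)}\ge\prod_{d\ge1}(1-|\lambda|^{-d})>0 .\qedhere$$
\end{proof}

\subsection{Truncation}
Expand $h_L$ in \eqref{eq:P} in a Fourier series and use \eqref{eq:trace}. After translating $\theta$, we have in $L^2$
$$\pm\sqrt LP(\theta)=\frac1{\sqrt L}\sum_t\hat h\Big(\frac tL\Big)z(t)e(-t\theta),\qquad z(t)=\sum_{\nu\ne0}f^\sharp(\nu)e_N(\nu c_t/2),$$
except that $z(t)=o(1)$ when $\ord(A,N)\mid t$. The sign is harmless, since the Gaussian is symmetric. For $K>1$ put
$$Y_L(\theta)=\frac1{\sqrt L}\sum_{L/K\le|t|\le KL}\hat h\Big(\frac tL\Big)e(-t\theta)\sum_{0<|\nu|\le K}f^\sharp(\nu)e_N(\nu c_t/2).$$
This function is real. It is well defined because $0<|2-\tr A^t|<N$ in the range of summation.

The numbers $f^\sharp(\nu)$ are summable, $\hat h$ is continuous, and
$$\frac1L\sum_t\hat h(t/L)^2=\int\hat h^2=1 .$$
So by Parseval's identity, we can choose $K$ and $\rho>1$ such that $Y_{L'}$ is as close as we wish to $\pm\sqrt LP$ in $L^2$, for all large $N$. Here $L'$ is the largest power of $\rho$ not exceeding $L$. We can also arrange that the limit, as $L\to\infty$, of
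$$V_L=\frac1L\sum_{L/K\le|t|\le KL}\hat h\Big(\frac tL\Big)^2\sum_{0<|\nu|\le K}f^\sharp(\nu)^2$$
is as close as we wish to $\sum_\nu f^\sharp(\nu)^2$.

\subsection{The moments}
Let $g_k(L)$ be the $k$-th moment of a centered Gaussian of variance $V_L$.

\begin{prop}\label{prop:gauss}
Fix $k$ and $K$. If $L$ is large, $L=o(\log X)$, and $L$ does not depend on $N\in[X,2X)$, then
$$\bE_X\Big(\int_0^1Y_L^k\,d\theta-g_k(L)\Big)^2\ll L^{-1/2}.$$
\end{prop}

\begin{proof}
It suffices to show that $\bE_X(\int Y_L^k)^j=g_k(L)^j+O(L^{-1/2})$ for $j=1,2$. Put $l=jk$. The left side equals
$$L^{-l/2}\sum_{(t_i,\nu_i)_{i\le l}}\ \prod_i\hat h\Big(\frac{t_i}L\Big)f^\sharp(\nu_i)\cdot\bE_X\,e_N\Big(\frac12\sum_i\nu_ic_{t_i}\Big).$$
Here the indices form $j$ groups of size $k$, and the $t_i$ in each group sum to zero. For $s>0$ put $m_s=\sum_{|t_i|=s}\operatorname{sgn}(t_i)\nu_i$, so that $\sum_i\nu_ic_{t_i}=\sum_sm_sc_s$.

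Suppose that some $m_s$ is nonzero. Apply Lemma \ref{lem:denom} to the largest such $s$, which is at least $L/K$. The bounded fraction $\frac12\sum m_sc_s$ then has denominator between $e^{c'\sqrt L}$ and $e^{O(L)}\le X^{1/10}$, for some $c'>0$. By Lemma \ref{lem:kloos} the average is $O_\kappa(L^{-\kappa})$ for every $\kappa$. There are $O(L^l)$ terms, so these are negligible.

Suppose that all $m_s$ vanish. Then the average is $1$, and each value $|t_i|$ occurs at least twice. Terms with fewer than $l/2$ distinct values contribute $O(L^{-1/2})$. In the remaining terms the indices are paired, and each pair has the form $(t,\nu),(-t,\nu)$ or $(t,\nu),(t,-\nu)$. If some pair is of the second kind, or joins two different groups, then the condition on a group is a nontrivial linear equation in the $l/2$ values. Such terms contribute $O(1/L)$. What is left is a sum over pairings within each group, in which every pair contributes $V_L$, up to a total error $O(1/L)$. This gives $g_k(L)^j$.
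\end{proof}

As $N$ runs through $[X,2X)$, the numbers $L'$ lie in a geometric progression, and the smallest of them tends to infinity with $X$. Sum the bound of Proposition \ref{prop:gauss} over this progression. It follows that $\int Y_{L'}^k-g_k(L')\to0$ in probability with respect to $N\in[X,2X)$, for each $k$. By the method of moments and the $L^2$ approximation above, the L\'evy distance between the law of $\sqrt LP$ and the stated Gaussian tends to zero in probability. Hence it tends to zero along a set of primes of density one. This proves Theorem \ref{thm:C}. \qed

\section{Discussion}\label{sec:discussion}
\subsection{Generic and arithmetic behaviour}
The variance in Theorem \ref{thm:C} is the arithmetic one of \cite{KRAnnals,KRR}. Theorems \ref{thm:A} and \ref{thm:B} involve only the classical variance and the Lyapunov exponent. So the spectrum of the block, unlike its trace, does not detect the Hecke symmetries in our ranges. Theorem \ref{thm:B} also shows that fast classical mixing is not enough for the entries to behave independently: correlations of smooth observables decay in bounded time, yet the semicircle appears only when $L/t_E\to\infty$.

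\subsection{Exceptional primes}
Theorem \ref{thm:C} does not hold for all primes. Given $L$, choose a prime $N\equiv1$ modulo $2\prod_{t\le L^2}(2-\tr A^t)$. Then $L=o(\log N)$. By \eqref{eq:recip}, $e_N(\nu c_t/2)=e(-\nu c_t/2)+O_\nu(1/N)$ for $0<|t|\le L^2$, and $c_t$ converges as $t\to\pm\infty$. Thus $Y_L$ is close in $L^2$ to a sum with slowly varying coefficients on each side of the origin, and $\sqrt LP\to0$ in measure along these primes.

\subsection{The remaining window lengths}
Two ranges are left open by Theorem \ref{thm:A}. The first lies between $(\log N)^{3/2-\eps}$ and $N^{\beta(N)}$. There everything in Section \ref{sec:window} remains valid except the appeal to Proposition \ref{prop:phases}. What is missing is cancellation in very short sums of $e(\ell(A^t)/N)$, a question of the same kind as the distribution of the digits of $1/N$.

The second range is $L=N^\alpha$ with $\alpha$ fixed. For small $\alpha$ we obtain only an approximate law, and for large $\alpha$ nothing. High moments then involve many relations $\sum n_iA^{s_i}\equiv0\pmod N$ that do not hold over $\bZ$, and our argument does not control their phases.

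Finally, Theorem \ref{thm:C} treats long windows only. It does not settle the Gaussian conjecture in the range $L>N^{1/2}$ studied in \cite{KRR,Ros}.

\appendix
\section{Proof of Lemma \ref{lem:W}}\label{app}
\subsection{Part (1)}
Let $\pi$ be irreducible with $m\ge2$. Consider the multigraph whose vertices are the blocks and whose edges are $([i],[i+1])$ for $i<k$. It stays connected when any one edge is deleted. Indeed, the paths $[1],\dots,[i]$ and $[i+1],\dots,[k]$ share a vertex, because $i$ is not a cut point.

Give each edge $u=(b,c)$ the length $|y_u|=|y_b-y_c|$, and take a spanning tree $\mathcal T$ of least total length. Delete its longest edge. Some edge outside $\mathcal T$ reconnects the two parts, and by minimality that edge is at least as long as every edge of $\mathcal T$. Therefore
$$w_\pi(y)\le\prod_{u\in\mathcal T}(1+|y_u|)^{-1-1/m}.$$
There are at most $4^m$ spanning trees, and for each of them the right side has integral $(2m)^{m-1}$. This proves the first claim. The second follows from $|S(y)|\le2/(1+|y|)$ and dominated convergence.

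\subsection{Part (2)}
The second claim is immediate from the definition. For the first, let $\pi$ be irreducible without crossings. Then $[1]=[k]$, so the integrand does not depend on $x$ or $\tau$. If $m\ge2$, some block has the form $\{i,i+1\}$ with $1<i<k-1$. Integrate over its variable, using $S(0)=1$ and $S*S=S$. The result is the integral attached to $\pi$ with this block removed. By induction, $W_\pi=1$.

\subsection{Part (3)}
Put $J=[-\frac12,\frac12]$. Given $x_0=x\in J$, consider the equations
\begin{equation}\label{eq:toep}
(x_i-x_{i-1})+(x_j-x_{j-1})=0,\qquad\{i<j\}\in\pi .
\end{equation}
They determine the variables $x_j$ indexed by the larger elements of the blocks in terms of the $m$ variables $x_i$ indexed by the smaller ones. Let $p_\pi(x)$ be the volume of the set of these $m$ variables for which all of $x_1,\dots,x_k$ lie in $J$. By \cite{BDJ}, the $2m$-th moment of the Toeplitz law is $\sum_\pi\int_Jp_\pi(x)\,dx$. So it suffices to show that $W_\pi(0,x)=p_\pi(x)$.

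The equations force $x_i=x$ at each cut point and at $i=k$. Hence $p_\pi$ is a product over components, and we may assume that $\pi$ is irreducible. Writing each factor $S$ as a Fourier integral, we get
$$G_{\pi,x}(y)=\int_{J^{k-1}}e\Big(\sum_{i=1}^ky_{[i]}(x_{i-1}-x_i)\Big)dx_1\cdots dx_{k-1},\qquad x_0=x_k=x .$$
This is invariant under a common translation of the $y_b$, so we may normalize $y_{[k]}=0$ instead of $y_{[1]}=0$. Insert the factor $e^{-\eps|y|^2}$, integrate over $y$, and let $\eps\to0$. This imposes \eqref{eq:toep} for the blocks other than $[k]$, with Jacobian $1$. The equation for $[k]$ follows from the others.

The boundary of $J^{k-1}$ does not affect this limit. Indeed, since there is no cut point, each $x_i$ with $0<i<k$ is a nonconstant affine function on the solution space of \eqref{eq:toep}. Hence $W_\pi(0,x)=p_\pi(x)$. \qed

\begin{thebibliography}{99}
\bibitem{Akh} N.~I. Akhiezer, \emph{The classical moment problem}, Oliver and Boyd, 1965.
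\bibitem{BFL} A.~Belin, Y.~Fu and F.~La Rocca, \emph{Microcanonical operator spectrum, BPS chaos and free probability theory}, arXiv:2609.22422.
\bibitem{BouMordell} J.~Bourgain, \emph{Mordell's exponential sum estimate revisited}, J. Amer. Math. Soc. 18 (2005), 477--499.
\bibitem{BouCat} J.~Bourgain, \emph{A remark on quantum ergodicity for CAT maps}, in Geometric aspects of functional analysis, Lecture Notes in Math. 1910, Springer, 2007, 89--98.
\bibitem{BC} J.~Bourgain and M.-C. Chang, \emph{A Gauss sum estimate in arbitrary finite fields}, C. R. Math. Acad. Sci. Paris 342 (2006), 643--646.
\bibitem{BDJ} W.~Bryc, A.~Dembo and T.~Jiang, \emph{Spectral measure of large random Hankel, Markov and Toeplitz matrices}, Ann. Probab. 34 (2006), 1--38.
\bibitem{Dav} H.~Davenport, \emph{Multiplicative number theory}, third edition, Springer, 2000.
\bibitem{Eck} B.~Eckhardt, S.~Fishman, J.~Keating, O.~Agam, J.~Main and K.~M\"uller, \emph{Approach to ergodicity in quantum wave functions}, Phys. Rev. E 52 (1995), 5893--5903.
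\bibitem{ES} L.~Erd\H os and D.~Schr\"oder, \emph{Phase transition in the density of states of quantum spin glasses}, Math. Phys. Anal. Geom. 17 (2014), 441--464.
\bibitem{FP} M.~Feingold and A.~Peres, \emph{Distribution of matrix elements of chaotic systems}, Phys. Rev. A 34 (1986), 591--595.
\bibitem{HM} C.~Hammond and S.~J. Miller, \emph{Distribution of eigenvalues for the ensemble of real symmetric Toeplitz matrices}, J. Theoret. Probab. 18 (2005), 537--566.
\bibitem{HB} J.~H. Hannay and M.~V. Berry, \emph{Quantization of linear maps on a torus: Fresnel diffraction by a periodic grating}, Physica D 1 (1980), 267--290.
\bibitem{IS} F.~Iniguez and M.~Srednicki, \emph{Microcanonical truncations of observables in quantum chaotic systems}, arXiv:2305.15702.
\bibitem{Katz} N.~M. Katz, \emph{Convolution and equidistribution: Sato--Tate theorems for finite-field Mellin transforms}, Ann. of Math. Studies 180, Princeton, 2012.
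\bibitem{KRR} P.~Kurlberg, L.~Rosenzweig and Z.~Rudnick, \emph{Matrix elements for the quantum cat map: fluctuations in short windows}, Nonlinearity 20 (2007), 2289--2304.
\bibitem{KRHecke} P.~Kurlberg and Z.~Rudnick, \emph{Hecke theory and equidistribution for the quantization of linear maps of the torus}, Duke Math. J. 103 (2000), 47--77.
\bibitem{KRQE} P.~Kurlberg and Z.~Rudnick, \emph{On quantum ergodicity for linear maps of the torus}, Comm. Math. Phys. 222 (2001), 201--227.
\bibitem{KRAnnals} P.~Kurlberg and Z.~Rudnick, \emph{On the distribution of matrix elements for the quantum cat map}, Ann. of Math. 161 (2005), 489--507.
\bibitem{MRSTT} K.~Matom\"aki, M.~Radziwi\l\l, X.~Shao, T.~Tao and J.~Ter\"av\"ainen, \emph{Singmaster's conjecture in the interior of Pascal's triangle}, Q. J. Math. 73 (2022), 1137--1177.
\bibitem{MN} J.~A. Mingo and A.~Nica, \emph{Random unitaries in non-commutative tori, and an asymptotic model for $q$-circular systems}, Indiana Univ. Math. J. 50 (2001), 953--987.
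\bibitem{PFK} S.~Pappalardi, L.~Foini and J.~Kurchan, \emph{Microcanonical windows on quantum operators}, arXiv:2304.10948.
\bibitem{RDSG} J.~Richter, A.~Dymarsky, R.~Steinigeweg and J.~Gemmer, \emph{Eigenstate thermalization hypothesis beyond standard indicators: emergence of random-matrix behavior at small frequencies}, arXiv:2007.15070.
\bibitem{Ros} L.~Rosenzweig, \emph{On the fluctuations of matrix elements of the quantum cat map}, arXiv:0909.1410.
\bibitem{Spe} R.~Speicher, \emph{A non-commutative central limit theorem}, Math. Z. 209 (1992), 55--66.
\bibitem{Wang} J.~Wang, J.~Richter, M.~H. Lamann, R.~Steinigeweg, J.~Gemmer and A.~Dymarsky, \emph{Emergence of unitary symmetry of microcanonically truncated operators in chaotic quantum systems}, arXiv:2310.20264.
\end{thebibliography}

\end{document}
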